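\documentclass[11pt,a4paper]{article}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{microtype}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\renewcommand{\paragraph}[1]{\medskip\noindent\textbf{#1.\;}}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\Adm}{\mathcal A}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\norm}[1]{\lVert #1\rVert}
\DeclareMathOperator{\supp}{supp}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{inftheorem}{Informal Theorem}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\newtheorem{example}{Example}
\newtheorem{question}{Open Question}

\title{Exact Equilibria of Asymmetric First-Price Auctions\\ with Priority Tie-Breaking in Polynomial Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

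\begin{document}
\maketitle

\begin{abstract}
We consider first-price auctions with independent private values, any number of asymmetric bidders, and any finite bidding space. Equilibrium computation is known to be PPAD-hard in this setting under a specially designed tie-breaking rule. We prove that it is solvable in polynomial time when ties are broken by a publicly known priority order. For discrete priors, the auction always has an \emph{exact} mixed Bayes-Nash equilibrium with \emph{rational} probabilities, and we find one by solving a single linear program. For continuous priors, we compute an $\eps$-approximate pure equilibrium in time polynomial in the input size and $\log(1/\eps)$, and we show that the equilibrium is unique whenever every prior has $0$ in its support. These results rest on a change of variables that turns the auction into a constant-sum polymatrix game. Finally, we show that under the same tie-breaking rule the problem is PPAD-hard for subjective priors, even with three bids.
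\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

In a first-price auction, the bidders submit sealed bids for an item, and a highest bidder buys it at the price that she named. The format is used to award public contracts and to sell online advertising. Its rules are simple, but bidding well is not: a lower bid leaves a larger profit and a smaller chance of winning, and the right balance depends on how the competitors bid. Since Vickrey~\cite{Vic61}, this interaction has been analysed through its \emph{Bayes-Nash equilibria}.

The central model of the theory is that of \emph{independent private values (IPV)}, in which the values are drawn independently from commonly known distributions. When these distributions differ between bidders, much is known about existence and uniqueness~\cite{Leb99,MR00,Ath01,MR03,Leb06}, but closed-form equilibria are rare. In practice one turns to numerical methods, following Marshall et al.~\cite{MMRS94}.

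The complexity of the problem was first studied by Filos-Ratsikas, Giannakopoulos, Hollender, Lazos and Po\c{c}as~\cite{FGHLP23}, for continuous values and a finite bidding space. Filos-Ratsikas, Giannakopoulos, Hollender and Kokkalis~\cite{FGHK24} then treated discrete values, for which equilibria in general have to be mixed. Both papers prove PPAD-completeness for \emph{subjective} priors, where two bidders may disagree about the distribution of a third. Chen, Chen, Cui, Pires and Stockwell~\cite{CCCPS26} recently proved PPAD-completeness for \emph{correlated} priors. Within the IPV model, Chen and Peng~\cite{CP23} proved PPAD-completeness under a ``trilateral'' tie-breaking rule that is part of the input.

The known algorithms for finite bidding spaces, all for uniform tie-breaking, are polynomial only in restricted cases. They require identical priors~\cite{FGHK24,FGHK26}, or a constant number of bidders and bids~\cite{FGHLP23}, or a constant approximation error~\cite{CP23,FGHK25}. The IPV model is the main open problem of~\cite{FGHK24}, and it is described as wide open in~\cite{CCCPS26}. To our knowledge, the following question had no positive answer for \emph{any} tie-breaking rule.

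\begin{question}\label{q:main}
Can equilibria of first-price auctions with independent private values be computed in polynomial time, for arbitrary priors and arbitrarily many bidders and bids?
\end{question}

\subsection{Our Results and Discussion}

We give a positive answer for \emph{priority tie-breaking}: the bidders are numbered in advance, and a tie goes to the tied bidder with the smallest number.

\subsubsection{Discrete priors}
Our main result needs no approximation parameter and no assumption on the priors.

\begin{inftheorem}\label{inf:discrete}
Every first-price auction with discrete independent private values, discrete bids and priority tie-breaking has an exact mixed Bayes-Nash equilibrium with rational probabilities. Such an equilibrium can be computed in polynomial time.
\end{inftheorem}

Even the first sentence is unexpected. With $n$ bidders, the equilibrium conditions are polynomial inequalities of degree $n-1$, and already three-player games can have only irrational equilibria~\cite{Nas51}. We prove the theorem for a larger class of winner-take-all games. It therefore also covers reserve prices, bidder-specific bidding spaces, scoring rules, risk-averse bidders, and price competition with private costs (Remark~\ref{rem:extensions}).

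\subsubsection{Continuous priors}
For continuous values, the setting of~\cite{FGHLP23,CP23}, we compute pure equilibria with exponentially small error.

\begin{inftheorem}\label{inf:continuous}
With continuous independent private values, discrete bids and priority tie-breaking, an $\eps$-approximate pure Bayes-Nash equilibrium can be computed in time polynomial in the input size and $\log(1/\eps)$. If every prior has $0$ in its support, then the exact equilibrium is unique.
\end{inftheorem}

The approximation is in the interim sense: it holds for every value of every bidder.

\subsubsection{Subjective priors and the role of tie-breaking}
Priority tie-breaking does not make the auction easy by itself.

\begin{inftheorem}\label{inf:subjective}
With discrete subjective priors and priority tie-breaking, computing an $\eps$-approximate mixed Bayes-Nash equilibrium is PPAD-hard for a constant $\eps>0$, even with three bids.
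\end{inftheorem}

Thus, for one and the same auction, a common prior makes the difference between polynomial time and PPAD-hardness. Likewise, Informal Theorem~\ref{inf:continuous} and the hardness result of~\cite{CP23} show that, within the IPV model, the tie-breaking rule alone can make this difference.

We stress that~\cite{FGHLP23,FGHK24} pose their question for \emph{uniform} tie-breaking, which is priority tie-breaking with a uniformly random order that is hidden from the bidders. Our theorems do not cover that game. They do apply if the seller draws the same random order and announces it before the bidding. The resulting auction is anonymous, allocates every fixed bid profile as the uniform rule does, and can be solved in polynomial time once the order is announced.

\subsubsection{Techniques}
Under priority tie-breaking, the pairs (bidder, bid) are totally ordered, and a winning probability is a product with one factor for each opponent. The logarithm of a utility is therefore a sum. We give the value of a bidder at quantile $q$ the weight $dq/q$. If strategies are monotone, the logarithm of the utility of bidding $b$ with value $v$ becomes
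\[
\ln(v-b)\;-\;(\text{total weight of the opposing values that beat this bid}).
\]
Of any two opposing bids, exactly one beats the other. So the weighted sum of the second terms does not depend on the strategies at all. The interaction is constant-sum, and its equilibria solve a linear program.

Two obstacles remain. The coefficients of the program are logarithms, and the weight $dq/q$ has infinite total mass. A generic linear program would give probabilities involving roots and exponentially large powers of the input numbers. We show that, in suitable coordinates, each optimal vertex of our program is determined by equations of the form $Y_k-Y_l=\text{constant}$. It is therefore an integer combination of the coefficients with small multipliers. This lets us solve the program with rounded logarithms and a finite total weight, and then remove both errors exactly. For continuous priors, the constant-sum identity yields a strongly monotone variational inequality.

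\subsection{Further Related Work}

Our linear program is an instance of the one given by Cai, Candogan, Daskalakis and Papadimitriou~\cite{CCDP16} for zero-sum polymatrix games, a class that goes back to Bregman and Fokin~\cite{BF98}. Logarithms of bid distributions are standard in the first-order conditions for continuous bids~\cite{Leb99,JL22}, and deriving monotone strategies from log-supermodularity is standard too~\cite{Ath01}. The closest precursor of our constant-sum identity that we know is in~\cite{CP23}. There, a first-order approximation of a three-bid auction gives a skew-symmetric matrix, which obstructs the hardness reduction and motivates the trilateral rule. Our integrality lemma is related to Bouchet's theorem on the unimodularity of circle graphs~\cite{Bou87}, though we give a direct proof. Rational solutions of a program with logarithms are also familiar from linear markets~\cite{EG59}.

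Bichler et al.~\cite{BLOPW23} show that the usual variational inequality of the first-price auction is not monotone and fails the Minty condition. Ours uses different variables and different payoffs. Wang, Shen and Zuo~\cite{WSZ20} give an algorithm for discrete values and \emph{continuous} bids, with ties resolved by an additional second-price auction. Tie-breaking in favour of a designated bidder also appears in work on the price of anarchy, e.g.,~\cite{JL22}.

\section{Preliminaries}

We follow the model of~\cite{FGHK24}, except for the tie-breaking rule. There are bidders $N=\{1,\dots,n\}$ with $n\ge2$, and a bidding space $B=\{b_0,\dots,b_m\}$ with $m\ge1$ and $0=b_0<\dots<b_m\le1$. Bidder $i$ has a value in a set $V_i\subseteq[0,1]$. Among the highest bidders, the one with the smallest index wins. Her utility is her value minus her bid, and all others have utility $0$.

\paragraph{Bayesian priors}
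In the IPV model, the values are drawn independently from commonly known distributions $F_1,\dots,F_n$. We consider two variants.
\begin{itemize}
\item[---] In a \emph{discrete first-price auction (DFPA)}, each $V_i$ is finite and $F_i$ has mass function $f_i$. For IPV we take $V_i$ to be the support of $F_i$. A value of probability zero affects nobody else, and can be given a best response afterwards.
\item[---] In a \emph{continuous first-price auction (CFPA)}, $V_i=[0,1]$ and each $F_i$ is a $\Lambda$-Lipschitz distribution function with $F_i(0)=0$ and $F_i(1)=1$. In particular, $\Lambda\ge1$.
\end{itemize}
With \emph{subjective priors}, bidder $i$ instead believes that the other values are independent with distributions $F_{i,j}$, $j\ne i$. These occur only in Section~\ref{sec:subjective} and Appendix~\ref{app:hardness}.

\subsection{The Auction Game}

A (mixed) strategy $\beta_i$ maps each value in $V_i$ to a distribution over $B$. It is \emph{pure} if each of these distributions is a single bid. It is \emph{monotone} if $\max\supp\beta_i(v)\le\min\supp\beta_i(v')$ whenever $v<v'$. As usual, we assume \emph{no overbidding}: $\beta_i(v)$ is supported on bids $b\le v$. Under a profile $\beta$, bidder $i$ wins with bid $b$ with probability
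\begin{equation}\label{eq:H}
H_i(b)=\prod_{j<i}\Pr[j\text{ bids less than }b]\cdot\prod_{j>i}\Pr[j\text{ bids at most }b],
\end{equation}
and her utility at value $v$ is $u_i(b;v)=(v-b)H_i(b)$.

\begin{definition}[$\eps$-approximate Bayes-Nash equilibrium]
A profile $\beta$ is an \emph{$\eps$-approximate mixed Bayes-Nash equilibrium ($\eps$-MBNE)} if
\[
\mathbb E_{b\sim\beta_i(v)}[u_i(b;v)]\ \ge\ u_i(b';v)-\eps
\qquad\text{for all } i\in N,\ v\in V_i,\ b'\in B.
\]
If $\beta$ is pure, we call it an \emph{$\eps$-PBNE}. For $\eps=0$ the equilibrium is \emph{exact}.
\end{definition}

\paragraph{Representation}
Bids, discrete values and probabilities are rationals written in binary. In a CFPA, $\Lambda$ is given in binary, and we assume that $F_i$ can be evaluated at a rational point, to $k$ bits, in time polynomial in $k$ and the sizes of the point and the input. This covers piecewise-polynomial densities. A monotone pure strategy of a CFPA is given by \emph{jump points} $0=\alpha_{i,0}\le\alpha_{i,1}\le\dots\le\alpha_{i,m+1}=1$. The bidder bids $b_k$ on $(\alpha_{i,k},\alpha_{i,k+1}]$, and bids $0$ at value $0$.

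\subsection{Ranked Auctions}

The next definition isolates what we use about a DFPA.

\begin{definition}[Ranked auction]\label{def:ranked}
A \emph{ranked auction} has bidders $N$ with independent discrete priors $(V_i,f_i)$. A \emph{type} is a pair $\tau=(i,v)$ with $v\in V_i$. We write $T_i$ for the set of types of bidder $i$, ordered by value, and $T=\bigcup_iT_i$. In addition we are given:
\begin{itemize}
\item[---] a finite totally ordered set $(S,\prec)$ of \emph{slots}, partitioned into $S_1,\dots,S_n$, where we write $o(s)=i$ for $s\in S_i$;
\item[---] for each $\tau\in T_i$, a nonempty set $A_\tau\subseteq S_i$ and a rational \emph{reward} $r_{\tau,s}>0$ for each $s\in A_\tau$.
\end{itemize}
The pairs in $\Adm=\{(\tau,s):s\in A_\tau\}$ are \emph{admissible}. Two admissible pairs $(\tau,s')$ and $(\tau',s)$ \emph{cross} if $\tau<\tau'$ are types of the same bidder and $s\prec s'$. Whenever this happens, we require that $(\tau,s)$ and $(\tau',s')$ be admissible too, and that
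\begin{equation}\label{eq:SC}
r_{\tau,s}\,r_{\tau',s'}>r_{\tau,s'}\,r_{\tau',s}.
\end{equation}
Each bidder learns her type $\tau$ and picks a slot in $A_\tau$. The bidder with the highest slot receives her reward, and the others receive $0$.
\end{definition}

A profile $\beta$ assigns to each type $\tau$ a distribution $\beta(\tau)$ over $A_\tau$. Slot $s$ then wins with probability $H_s=\prod_{j\ne o(s)}\Pr[j\text{ picks a slot below }s]$. The profile is an \emph{equilibrium} if each $\beta(\tau)$ is supported on maximizers of $r_{\tau,s}H_s$ over $s\in A_\tau$. It is \emph{monotone} if no two pairs in its support cross.

\begin{lemma}\label{lem:ranked}
From a DFPA with IPV we can construct in polynomial time a ranked auction whose monotone equilibria are monotone exact MBNE of the DFPA.
\end{lemma}
\begin{proof}
Let $S_i=\{i\}\times B$, and let $(i,b)\prec(j,b')$ if $b<b'$, or if $b=b'$ and $i>j$. A type $(i,v)$ with $v>0$ may use the slots $(i,b)$ with $b<v$, for a reward of $v-b$. A type $(i,0)$ may use only the bid $0$, for a reward of $1$. If two pairs cross, their values $v<v'$ and bids $b<b'$ satisfy $b<b'<v<v'$. So all four pairs are admissible, and~\eqref{eq:SC} follows from
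\begin{equation}\label{eq:logsuper}
(v-b)(v'-b')-(v-b')(v'-b)=(v'-v)(b'-b)>0.
\end{equation}
The winning probabilities agree with~\eqref{eq:H}. In the DFPA, admissible bids have nonnegative utility and all other bids have nonpositive utility. Hence a best admissible bid is a best bid.
\end{proof}

\begin{remark}\label{rem:extensions}
Definition~\ref{def:ranked} also captures the following, provided that the rewards are rational.
\begin{itemize}
\item[---] \emph{Bidder-specific bidding spaces and scoring rules.} Order the slots by a score that is strictly increasing in each bidder's own bid, and then by priority.
\item[---] \emph{Reserve prices.} Add the seller as a bidder with one type and one slot, placed above exactly those slots that miss the reserve.
\item[---] \emph{Risk aversion.} Use rewards $R_i(v-b)$, where $R_i$ is concave and strictly increasing with $R_i(0)=0$. Then~\eqref{eq:SC} follows from the strict concavity of $\ln R_i$.
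\item[---] \emph{Price competition with private costs.} Rank lower prices and lower costs higher. A seller with cost $c$ may post any price $p>c$ from a finite set, which we assume contains such a price. Her reward is $(p-c)Q_i(p)$, for an arbitrary demand $Q_i(p)>0$.
\end{itemize}
\end{remark}

\section{Exact Equilibria for Discrete Priors}\label{sec:discrete}

In this section we prove the formal version of Informal Theorem~\ref{inf:discrete}.

\begin{theorem}\label{thm:main}
Every ranked auction has a monotone equilibrium with rational probabilities, and one can be computed in polynomial time. In particular, a monotone exact MBNE of a DFPA with IPV and priority tie-breaking can be computed in polynomial time.
\end{theorem}

Fix a ranked auction and let $K=|\Adm|$. We first define an auxiliary game and solve it by linear programming. We then relate it to the auction, and study the vertices of the program. The algorithm is assembled in Section~\ref{sec:algorithm}.

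\subsection{A Constant-Sum Game}

For $y\in\R^S$ and $s\in S$, let
\[
L_s(y)=\sum_{t\succ s,\ o(t)\ne o(s)}y_t
\]
be the total weight that the other bidders place above $s$. We write $y(S_i)=\sum_{s\in S_i}y_s$.

\begin{lemma}[Constant-Sum Lemma]\label{lem:constantsum}
For every $y\in\R^S$, we have $\sum_{s\in S}y_sL_s(y)=\sum_{i<j}y(S_i)\,y(S_j)$.
\end{lemma}
\begin{proof}
Since $\prec$ is a total order, both sides are the sum of $y_sy_t$ over the unordered pairs $\{s,t\}$ with $o(s)\ne o(t)$.
\end{proof}

The auxiliary game is specified by \emph{weights} $w\in\R^T$ and \emph{gains} $a\in\R^{\Adm}$. We call $(w,a)$ \emph{valid} if all weights are positive and
\begin{equation}\label{eq:valid}
a_{\tau,s}+a_{\tau',s'}>a_{\tau,s'}+a_{\tau',s}\qquad\text{whenever $(\tau,s')$ and $(\tau',s)$ cross.}
\end{equation}
An \emph{allocation} is a vector $z\in\R^{\Adm}_{\ge0}$ with $\sum_{s\in A_\tau}z_{\tau,s}=w_\tau$ for every type $\tau$. For any $z\in\R^\Adm$ we write $L_s(z)$ for $L_s(y)$, where $y_t=\sum_\tau z_{\tau,t}$. The set of \emph{best responses} to $z$ is
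\[
E(z)=\bigl\{(\tau,s)\in\Adm:\ a_{\tau,s}-L_s(z)\ge a_{\tau,t}-L_t(z)\text{ for all }t\in A_\tau\bigr\}.
\]
An allocation $z$ is \emph{stable} if $\supp z\subseteq E(z)$.

\begin{lemma}\label{lem:nocross}
If $(w,a)$ is valid, then for every $z$, no two pairs in $E(z)$ cross.
\end{lemma}
\begin{proof}
Suppose that $(\tau,s'),(\tau',s)\in E(z)$ cross. Then $a_{\tau,s'}-L_{s'}(z)\ge a_{\tau,s}-L_s(z)$ and $a_{\tau',s}-L_s(z)\ge a_{\tau',s'}-L_{s'}(z)$. The sum of these inequalities contradicts~\eqref{eq:valid}.
\end{proof}

Following~\cite{CCDP16}, consider this linear program in the variables $z\in\R^\Adm$ and $\lambda\in\R^T$:
\begin{equation}\tag{LP}\label{LP}
\begin{aligned}
\text{minimize}\quad&\sum_{\tau\in T}w_\tau\lambda_\tau-\sum_{(\tau,s)\in\Adm}a_{\tau,s}z_{\tau,s}\\
\text{subject to}\quad&\lambda_\tau\ge a_{\tau,s}-L_s(z),\qquad z_{\tau,s}\ge0&&\text{for all }(\tau,s)\in\Adm,\\
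&\textstyle\sum_{s\in A_\tau}z_{\tau,s}=w_\tau&&\text{for all }\tau\in T.
\end{aligned}
\end{equation}

\begin{lemma}\label{lem:LP}
If $(w,a)$ is valid, then~\eqref{LP} has an optimal vertex. In every optimal solution $(z,\lambda)$, the allocation $z$ is stable, and $\lambda_\tau=a_{\tau,s}-L_s(z)$ holds exactly for the pairs in $E(z)$.
\end{lemma}
\begin{proof}
Let $W_i=\sum_{\tau\in T_i}w_\tau$. By Lemma~\ref{lem:constantsum}, at every feasible point the objective plus the constant $\sum_{i<j}W_iW_j$ equals
\begin{equation}\label{eq:gap}
\sum_{(\tau,s)\in\Adm}z_{\tau,s}\bigl(\lambda_\tau-a_{\tau,s}+L_s(z)\bigr),
\end{equation}
which is a sum of nonnegative terms.

To see that it can vanish, consider the finite game whose players are the types. Player $\tau$ picks a slot $s\in A_\tau$. She receives $a_{\tau,s}$, minus the total weight of the types of other bidders that pick a slot above $s$. If each player $\sigma$ picks slot $t$ with probability $z_{\sigma,t}/w_\sigma$, then the expected payoff of $s$ to $\tau$ is $a_{\tau,s}-L_s(z)$. A mixed Nash equilibrium exists~\cite{Nas51}, and it gives a stable allocation $z$. With $\lambda_\tau=\max_{s\in A_\tau}(a_{\tau,s}-L_s(z))$, the sum~\eqref{eq:gap} is $0$.

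So every term of~\eqref{eq:gap} vanishes at every optimal solution. Since $w_\tau>0$, each type has a slot with $z_{\tau,s}>0$. Hence $\lambda_\tau=\max_{s\in A_\tau}(a_{\tau,s}-L_s(z))$, and $z$ is stable. Finally, on the feasible region $z$ is bounded and $\lambda$ is bounded below. The region thus contains no line, and the optimum is attained at a vertex.
\end{proof}

\subsection{From Allocations to Bidding Strategies}

Let $0<\eta<\min_if_i(\min V_i)$. For a type $\tau=(i,v)$, let $q_\tau=\Pr[v_i\le v]$. Let $q_\tau^-=\Pr[v_i<v]$ if $v\ne\min V_i$, and let $q^-_\tau=\eta$ if $v=\min V_i$. One may think of each bidder as being absent with probability $\eta$, which is taken from her lowest value. Define
\begin{equation}\label{eq:data}
w^\eta_\tau=\ln\frac{q_\tau}{q_\tau^-},\qquad a^*_{\tau,s}=\ln r_{\tau,s}.
\end{equation}
By~\eqref{eq:SC}, the pair $(w^\eta,a^*)$ is valid. For an allocation $z$ with weights $w^\eta$, define
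\begin{equation}\label{eq:pi}
\pi_{\tau,s}=q_\tau\Bigl(\exp\bigl(-\textstyle\sum_{t\succ s}z_{\tau,t}\bigr)-\exp\bigl(-\sum_{t\succeq s}z_{\tau,t}\bigr)\Bigr),
\end{equation}
where $t$ ranges over $A_\tau$. This will be the probability that the bidder has type $\tau$ and picks slot $s$.

\begin{lemma}\label{lem:transfer}
Let $z$ be an allocation with weights $w^\eta$ whose support has no crossing pairs. Then $\pi\ge0$, $\supp\pi=\supp z$, and $\sum_{s\in A_\tau}\pi_{\tau,s}=q_\tau-q_\tau^-$ for every $\tau$. Moreover, for every slot $s$,
\begin{equation}\label{eq:transfer}
\prod_{j\ne o(s)}\Bigl(1-\sum_{\tau\in T_j}\ \sum_{t\in A_\tau,\,t\succ s}\pi_{\tau,t}\Bigr)=e^{-L_s(z)}.
\end{equation}
\end{lemma}
\begin{proof}
The first two claims are immediate. The sum $\sum_s\pi_{\tau,s}$ telescopes to $q_\tau(1-e^{-w_\tau^\eta})=q_\tau-q_\tau^-$.

Fix a bidder $j$. List her pairs in $\supp z$ as $e_1,e_2,\dots$, by decreasing type, and within a type by decreasing slot. Let $\sigma_k=z_{e_1}+\dots+z_{e_k}$, with $\sigma_0=0$. The types of $j$ above $\tau$ have total weight $\ln(1/q_\tau)$, so~\eqref{eq:pi} says that $\pi_{e_k}=\exp(-\sigma_{k-1})-\exp(-\sigma_k)$. Since no two pairs cross, the slots are non-increasing along the list. The pairs with slot above $s$ therefore form a prefix $e_1,\dots,e_k$. The factor of $j$ in~\eqref{eq:transfer} is then $\exp(-\sigma_k)$, and $\sigma_k$ is the weight that $j$ places above $s$. Multiplying over $j\ne o(s)$ proves~\eqref{eq:transfer}.
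\end{proof}

\subsection{The Vertices of the Linear Program}

By a \emph{form} we mean a homogeneous linear function of $(w,a)$ with integer coefficients. Its \emph{norm} is the sum of the absolute values of the coefficients. The next lemma is the reason why the equilibria are rational.

\begin{lemma}[Integrality Lemma]\label{lem:integral}
Let $(\tilde w,\tilde a)$ be valid and rational, let $(\tilde z,\tilde\lambda)$ be an optimal vertex of the corresponding program~\eqref{LP}, and let $E=E(\tilde z)$. We can compute in polynomial time forms $Z_e$, for $e\in\Adm$, of norm at most $6K$, such that $\tilde z_e=Z_e(\tilde w,\tilde a)$ for all $e$, and $Z_e$ is the zero form for $e\notin E$.
\end{lemma}
\begin{proof}
List $E$ as $e_1,\dots,e_p$, by increasing slot, and within a slot by increasing type. Write $e_k=(\tau_k,s_k)$. By Lemma~\ref{lem:nocross}, the types of any one bidder are non-decreasing along this list.

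Call two indices $k<l$ \emph{consecutive} if $\tau_k=\tau_l$ and no index between them has this type. In that case every index $h$ with $k<h<l$ belongs to another bidder, since otherwise $\tau_k\le\tau_h\le\tau_l$. Also, a pair of another bidder has its index between $k$ and $l$ if and only if its slot lies between $s_k$ and $s_l$. Hence every $z\in\R^\Adm$ that vanishes outside $E$ satisfies
\begin{equation}\label{eq:between}
L_{s_k}(z)-L_{s_l}(z)=\sum_{k<h<l}z_{e_h}\qquad\text{for consecutive }k<l.
\end{equation}

A vertex is the only solution of the system of its tight constraints, and Lemma~\ref{lem:LP} identifies these constraints. We eliminate $\lambda$ from the system, using~\eqref{eq:between}. It follows that $\tilde z$ is the only real vector $z$ that vanishes outside $E$ and satisfies
\begin{align*}
z_{e_k}&=0&&\text{whenever }\tilde z_{e_k}=0,\\
\textstyle\sum_{k<h<l}z_{e_h}&=\tilde a_{e_k}-\tilde a_{e_l}&&\text{for all consecutive }k<l,\\
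\textstyle\sum_{k:\,\tau_k=\tau}z_{e_k}&=\tilde w_\tau&&\text{for all }\tau\in T.
\end{align*}
Let $k(\tau)$ and $l(\tau)$ be the first and the last index of type $\tau$. To the third equation for $\tau$, add all equations of the second kind that belong to $\tau$. This gives an equivalent system, in which the left-hand side of the third equation is the sum of $z_{e_h}$ over the whole interval $k(\tau)\le h\le l(\tau)$.

Now substitute $Y_k=\sum_{h>k}z_{e_h}$ for $k=0,\dots,p$. This is a bijection onto the vectors $Y$ with $Y_p=0$, and the system becomes
\begin{align*}
Y_{k-1}-Y_k&=0&&\text{whenever }\tilde z_{e_k}=0,\\
Y_k-Y_{l-1}&=\tilde a_{e_k}-\tilde a_{e_l}&&\text{for all consecutive }k<l,\\
Y_{k(\tau)-1}-Y_{l(\tau)}&=\tilde w_\tau+\tilde a_{e_{k(\tau)}}-\tilde a_{e_{l(\tau)}}&&\text{for all }\tau\in T.
\end{align*}
Regard each equation as an edge, possibly a loop, of a graph on $\{0,\dots,p\}$. This graph is connected. Otherwise we could add $1$ to $Y$ on a component that does not contain $p$, and obtain a second solution.

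Each $Y_k$ is therefore a signed sum of the right-hand sides along a path from $k$ to $p$. The path has at most $p\le K$ edges, and each right-hand side is given by a form of norm at most $3$. So $Y_k$ is given by a form of norm at most $3K$, and $\tilde z_{e_k}=Y_{k-1}-Y_k$ by a form of norm at most $6K$. The paths are found by graph search.
\end{proof}

\subsection{The Algorithm}\label{sec:algorithm}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemma~\ref{lem:ranked}, it suffices to treat ranked auctions. Let $D$ be the least integer that is at least $2$ and bounds the numerators and denominators of the following rationals: all rewards, the numbers $q_\tau$ for the lowest type of each bidder, and the ratios $q_\tau/q_\tau^-$ for all other types. Set
\[
C=14K^2,\qquad\eta_0=D^{-C-1},\qquad\gamma=\frac{D^{-C}}{2C}.
\]
These numbers have polynomially many bits, and $\eta_0<1/D\le\min_if_i(\min V_i)$.

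\paragraph{Rounding the logarithms}
Compute a rational vector $(\tilde w,\tilde a)$ within $\gamma$ of $(w^{\eta_0},a^*)$ in every coordinate. We claim that every form $\ell$ of norm at most $C$ satisfies
\begin{equation}\label{eq:signs}
\ell(\tilde w,\tilde a)\ge0\quad\Longrightarrow\quad\ell(w^\eta,a^*)\ge0\ \text{ for all }\eta\in(0,\eta_0].
\end{equation}
Indeed, by~\eqref{eq:data} we can write
\begin{equation}\label{eq:monomial}
\ell(w^\eta,a^*)=\ln\rho+c\ln(1/\eta),
\end{equation}
where $c$ is an integer, $\rho$ is a ratio of two positive integers not exceeding $D^C$, and neither depends on $\eta$. The hypothesis gives $\ell(w^{\eta_0},a^*)\ge-C\gamma>-D^{-C}$. If $c\le-1$, this value would be at most $C\ln D-(C+1)\ln D\le-\ln2$, which is impossible. If $c=0$ and $\rho<1$, it would be at most $\rho-1\le-D^{-C}$, which is also impossible. So either $c=0$ and $\rho\ge1$, or $c\ge1$. In both cases~\eqref{eq:monomial} is nonnegative for all $\eta\le\eta_0$. This proves~\eqref{eq:signs}.

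The pair $(\tilde w,\tilde a)$ is valid. Indeed, validity asks that certain forms $\ell$ of norm at most $4$ be positive. They are positive at $(w^{\eta_0},a^*)$, so by~\eqref{eq:signs} applied to $-\ell$ they are positive at $(\tilde w,\tilde a)$.

\paragraph{Solving the program and undoing the rounding}
Compute an optimal vertex $(\tilde z,\tilde\lambda)$ of~\eqref{LP} for $(\tilde w,\tilde a)$, which takes polynomial time~\cite{GLS88}. Let $E$ and $Z=(Z_e)_{e\in\Adm}$ be as in Lemma~\ref{lem:integral}. The following forms are nonnegative at $(\tilde w,\tilde a)$:
\begin{align*}
&Z_e&&\text{for }e\in\Adm,\\
&\pm\bigl(\textstyle\sum_{s\in A_\tau}Z_{\tau,s}-w_\tau\bigr)&&\text{for }\tau\in T,\\
&a_{\tau,s}-L_s(Z)-a_{\tau,t}+L_t(Z)&&\text{for }(\tau,s)\in E,\ t\in A_\tau.
\end{align*}
Their norms are at most $12K^2+2\le C$. By~\eqref{eq:signs}, they are nonnegative at $(w^\eta,a^*)$ for every $\eta\in(0,\eta_0]$. Thus $z^\eta=Z(w^\eta,a^*)$ is an allocation with weights $w^\eta$, it is supported in $E$, and
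\begin{equation}\label{eq:BR}
r_{\tau,s}\,e^{-L_s(z^\eta)}\ \ge\ r_{\tau,t}\,e^{-L_t(z^\eta)}\qquad\text{for all }(\tau,s)\in E,\ t\in A_\tau.
\end{equation}
No two pairs in $E$ cross, so Lemma~\ref{lem:transfer} applies to $z^\eta$.

\paragraph{Letting $\eta$ tend to zero}
Let $\pi^\eta$ be given by~\eqref{eq:pi} for $z^\eta$. Each exponent in~\eqref{eq:pi} is the value of a known form of norm at most $C$. By~\eqref{eq:monomial}, each exponential is thus a monomial $\rho\eta^{d}$, with rational $\rho>0$ and integer $d$ that we can compute in polynomial time. The monomial is at most $1$ for all small $\eta$, so $d\ge0$. Hence $\pi^\eta_{\tau,s}$ is a polynomial in $\eta$. Let $\pi^0_{\tau,s}$ be its constant term. The algorithm outputs
\[
\beta(\tau)(s)=\frac{\pi^0_{\tau,s}}{f_i(v)}\qquad\text{for }\tau=(i,v)\text{ and }s\in A_\tau.
\]
Let $\eta\to0$ in Lemma~\ref{lem:transfer}. We obtain $\pi^0\ge0$, $\supp\pi^0\subseteq E$ and $\sum_s\pi^0_{\tau,s}=f_i(v)$. So $\beta$ is a monotone profile with rational probabilities. The left-hand side of~\eqref{eq:transfer} tends to the winning probability $H_s$ under $\beta$. In the limit, \eqref{eq:BR} therefore becomes $r_{\tau,s}H_s\ge r_{\tau,t}H_t$ for all $(\tau,s)\in E$ and $t\in A_\tau$. Hence $\beta$ is an equilibrium.
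\end{proof}

\begin{example}
Let bidders $1$ and $2$ have the known values $1/2$ and $1$, and let $B=\{0,1/4,1/2\}$. Each bidder has one type, of weight $\ln(1/\eta)$. For small $\eta$, the following allocation is stable. Bidder $1$ puts weight $\ln(3/2)$ on the bid $1/4$ and the rest on $0$. Bidder $2$ puts weight $\ln2$ on $1/4$ and the rest on $1/2$. By~\eqref{eq:pi}, bidder $1$ bids $1/4$ with probability $1/3$, and bidder $2$ bids $1/2$ with probability $1-2\eta$. Setting $\eta=0$ gives an exact equilibrium.
\end{example}

\section{Continuous Priors}\label{sec:continuous}

We now prove Informal Theorem~\ref{inf:continuous}. We keep the slots $S=N\times B$ and their order from Lemma~\ref{lem:ranked}.

\subsection{A Polynomial-Time Algorithm}

\begin{theorem}\label{thm:continuous}
Given a CFPA with IPV and priority tie-breaking, and a rational $\eps\in(0,1)$ in binary, a monotone $\eps$-PBNE can be computed in polynomial time.
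\end{theorem}

A map $\Phi\colon P\to\R^d$ is \emph{$\mu$-strongly monotone} if $\ip{\Phi(x)-\Phi(x')}{x-x'}\ge\mu\norm{x-x'}^2$ for all $x,x'\in P$, in the Euclidean norm. We use the following standard consequence of the ellipsoid method, proved for completeness in Appendix~\ref{app:VI}.

\begin{lemma}\label{lem:VI}
Let $P\subseteq\R^d$ be a nonempty polytope given by rational inequalities, and let $0<\mu\le M$ be given rationals. Let $\Phi\colon P\to\R^d$ be $\mu$-strongly monotone, $M$-Lipschitz, and computable to any number of bits in polynomial time. Then there is a unique $x^*\in P$ with
\begin{equation}\label{eq:VI}
\ip{\Phi(x^*)}{x-x^*}\ge0\qquad\text{for all }x\in P.
\end{equation}
A point of $P$ within distance $\gamma\in(0,1)$ of $x^*$ can be computed in time polynomial in the input size and $\log(1/\gamma)$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:continuous}]
Let $\delta=\min\{\eps/(5n),\ \min_k(b_k-b_{k-1})\}$.

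\paragraph{Logarithmic coordinates}
Let $\hat F_i(v)=(1-\delta)F_i(v)+\delta v$, and let $d_i(v)=-\ln\hat F_i(v)$ for $v\in[b_1,1]$. On this interval, $\hat F_i$ takes values in $[\delta^2,1]$ and has slopes (difference quotients) in $[\delta,\Lambda]$. So $d_i$ has a decreasing inverse $\nu_i\colon[0,d_i(b_1)]\to[b_1,1]$, whose slopes have absolute value in $[\delta^2/\Lambda,1/\delta]$. We can evaluate $\nu_i$ to any number of bits by bisection.

For $1\le k\le m$, compute a rational $c_{i,k}$ with $\max\{0,d_i(b_k)-\delta^2\}\le c_{i,k}\le d_i(b_k)$. Then $\theta_{i,k}=\nu_i(c_{i,k})$ lies in $[b_k,b_k+\delta]$, and so it is non-decreasing in $k$. Let
\[
P=\bigl\{x\in\R^{n\times m}:\ x_{i,1}\ge\dots\ge x_{i,m}\ge0\ \text{ and }\ x_{i,k}\le c_{i,k}\ \text{ for all }i,k\bigr\}.
\]
A point $x\in P$ encodes the jump points $\nu_i(x_{i,k})$. We extend it by the constants $x_{i,0}=\lceil\log_2(1/\delta)\rceil$ and $x_{i,m+1}=0$, and define
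\begin{align*}
L_{i,k}(x)&=\sum_{j<i}x_{j,k}+\sum_{j>i}x_{j,k+1}&&(0\le k\le m),\\
g_k(v)&=\ln(v-b_{k-1}+\delta)-\ln(v-b_k+\delta)&&(1\le k\le m,\ v\in[b_k,1]),\\
\Phi_{i,k}(x)&=g_k(\nu_i(x_{i,k}))+L_{i,k}(x)-L_{i,k-1}(x)&&(1\le k\le m).
\end{align*}

\paragraph{Strong monotonicity}
We have
\[
-g_k'(v)=\frac{b_k-b_{k-1}}{(v-b_{k-1}+\delta)(v-b_k+\delta)}\in\Bigl[\frac\delta4,\frac1\delta\Bigr].
\]
So $g_k\circ\nu_i$ is increasing, with slopes between $\mu=\delta^3/(4\Lambda)$ and $\delta^{-2}$.

For $x,x'\in P$, let $\xi=x-x'$, so that $\xi_{i,0}=\xi_{i,m+1}=0$. Define $y\in\R^S$ by $y_{(i,b_k)}=\xi_{i,k}-\xi_{i,k+1}$. Then $y(S_i)=0$ for all $i$, and $L_{i,k}(x)-L_{i,k}(x')=L_{(i,b_k)}(y)$. Summation by parts and Lemma~\ref{lem:constantsum} give
\[
\sum_{i}\sum_{k=1}^m\xi_{i,k}\bigl(L_{(i,b_k)}(y)-L_{(i,b_{k-1})}(y)\bigr)=\sum_{s\in S}y_sL_s(y)=0.
\]
Thus the affine part of $\Phi$ has a skew-symmetric matrix, and $\Phi$ is $\mu$-strongly monotone. This matrix has at most $2n$ nonzero entries in each row and column, all equal to $\pm1$. So $\Phi$ is $(\delta^{-2}+2n)$-Lipschitz, and Lemma~\ref{lem:VI} applies. Let $x^*$ solve~\eqref{eq:VI}, and put
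\[
\alpha_{i,0}=0,\qquad\alpha_{i,k}=\nu_i(x^*_{i,k})\quad(1\le k\le m+1),\qquad\hat H_{i,k}=e^{-L_{i,k}(x^*)}\in(0,1].
\]

\paragraph{Best responses}
Fix a bidder $i$ and drop her index. We claim that
\begin{equation}\label{eq:approxBR}
(v-b_k)\hat H_k\ \ge\ (v-b_l)\hat H_l-\delta\qquad\text{for all }0\le k,l\le m\text{ and }v\in(\alpha_k,\alpha_{k+1}].
\end{equation}
Let $U_h(v)=\ln\bigl((v-b_h+\delta)\hat H_h\bigr)$. The function $U_{h-1}-U_h$ is decreasing on $[b_h,1]$, and its value at $\alpha_h$ is $\Phi_h(x^*)$. As the interval $(\alpha_k,\alpha_{k+1}]$ is nonempty, we have $x_k^*>x^*_{k+1}$ if $k\ge1$. There are three cases with $l\ne k$.
\begin{itemize}
\item[---] Let $l<k$. Decreasing $x^*_{l+1},\dots,x^*_k$ by the same small amount keeps the point in $P$. By~\eqref{eq:VI}, $\sum_{h=l+1}^k\Phi_h(x^*)\le0$. Since $v>\alpha_h$ for these $h$, the sum is at least $U_l(v)-U_k(v)$.
\item[---] Let $l>k$ and $v>\theta_l$. For $k<h\le l$ we have $\theta_h<v\le\alpha_h$, and hence $x_h^*<c_h$. Increasing $x^*_{k+1},\dots,x^*_l$ by the same small amount thus keeps the point in $P$. By~\eqref{eq:VI}, $\sum_{h=k+1}^l\Phi_h(x^*)\ge0$. Since $b_h<v\le\alpha_h$, the sum is at most $U_k(v)-U_l(v)$.
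\item[---] Let $l>k$ and $v\le\theta_l$. Then $v-b_l\le\delta$, so the right-hand side of~\eqref{eq:approxBR} is at most $0$. The left-hand side is nonnegative.
\end{itemize}
In the first two cases $U_k(v)\ge U_l(v)$, which implies~\eqref{eq:approxBR}.

\paragraph{Rounding the jump points}
We must round without introducing a bid that is unused under $\alpha$. Let $\gamma=\delta/(4m\Lambda)$. By Lemma~\ref{lem:VI}, we can compute rationals $\hat\alpha_k$ with $|\hat\alpha_k-\alpha_k|\le\gamma$ for $1\le k\le m$. Set $\tilde\alpha_0=0$ and $\tilde\alpha_{m+1}=\hat\alpha_{m+1}=1$. For $k=m,\dots,1$, let
\[
\tilde\alpha_k=\begin{cases}\tilde\alpha_{k+1},&\text{if }\hat\alpha_{k+1}-\hat\alpha_k\le2\gamma,\\ \hat\alpha_k+\gamma,&\text{otherwise.}\end{cases}
\]
In the first case $\alpha_{k+1}\le\alpha_k+4\gamma$. Downward induction therefore gives
\[
\alpha_k\le\tilde\alpha_k\le\alpha_k+4\gamma(m+1-k)\le\alpha_k+\delta/\Lambda\qquad(1\le k\le m+1).
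\]
In the second case $\tilde\alpha_k<\hat\alpha_{k+1}-\gamma\le\alpha_{k+1}\le\tilde\alpha_{k+1}$, so $\tilde\alpha$ is non-decreasing. There is no overbidding, since $\tilde\alpha_k\ge\alpha_k\ge b_k$. Finally, $\alpha_k=\alpha_{k+1}$ implies $\tilde\alpha_k=\tilde\alpha_{k+1}$; note here that $\alpha_0<\alpha_1$ always holds.

The algorithm outputs the jump points $\tilde\alpha$ of all bidders. Under them,
\[
H_i(b_k)=\prod_{j<i}F_j(\tilde\alpha_{j,k})\prod_{j>i}F_j(\tilde\alpha_{j,k+1}).
\]
For all $j$ and $0\le k\le m+1$ we have $|F_j(\tilde\alpha_{j,k})-e^{-x^*_{j,k}}|\le2\delta$. Hence $|H_i(b_k)-\hat H_{i,k}|\le2n\delta$.

Now let $v\in(\tilde\alpha_{i,k},\tilde\alpha_{i,k+1}]$. Then $(\alpha_{i,k},\alpha_{i,k+1}]$ is nonempty and contains $v'=\min\{v,\alpha_{i,k+1}\}$, and $|v-v'|\le\delta$. Applying~\eqref{eq:approxBR} at $v'$, we get for every $l$ that
\[
u_i(b_l;v)-u_i(b_k;v)\le(v'-b_l)\hat H_{i,l}-(v'-b_k)\hat H_{i,k}+\delta+4n\delta\le(4n+2)\delta\le\eps.
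\]
At value $0$, the bid $0$ is optimal. So the output is an $\eps$-PBNE.
\end{proof}

\subsection{Uniqueness}

The Constant-Sum Lemma also pins down the equilibrium. The hypothesis below holds whenever every prior has $0$ in its support.

\begin{theorem}\label{thm:unique}
Consider a CFPA with IPV and priority tie-breaking in which $F_i(b_1)>0$ for all $i$. It has a monotone exact PBNE $\beta$. Every exact MBNE $\beta'$ satisfies $\beta_i'(v)=\beta_i(v)$ for all $i$ and $F_i$-almost all $v$.
\end{theorem}
\begin{proof}
For existence, let $\eps\to0$ in Theorem~\ref{thm:continuous} and take a convergent subsequence of jump points. Winning probabilities are continuous in the jump points. So the equilibrium inequalities hold in the interior of each limiting interval, and by continuity at its right endpoint.

Now consider any exact MBNE. Values below $b_1$ bid $0$, so the bid $b_1$ wins with positive probability. Every value $v>b_1$ thus has positive utility. It uses only bids $b<v$, and it uses the bid $0$ only if the bidder is bidder $1$. Call a slot $(i,b)$ \emph{live} if $b>0$ or $i=1$.

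Two distinct bids with positive winning probabilities have utilities that are distinct affine functions of $v$. So all but finitely many values $v>b_1$ have a unique best response. By~\eqref{eq:logsuper}, this best response is non-decreasing in $v$. Up to finitely many values, the equilibrium is therefore pure and monotone.

Let $\omega_i$ be the finite measure $dF_i/F_i$ on $(b_1,1]$. As $F_i$ is continuous, $\omega_i((v,1])=-\ln F_i(v)$ for $v\ge b_1$. Let $y_{(i,b)}=\omega_i(\{v:\beta_i(v)=b\})$, and define $y'$ from $\beta'$ in the same way. If $s$ is live and $j\ne o(s)$, then the values with which $j$ beats $s$ form, up to a null set, an upper subinterval of $(b_1,1]$. Hence $s$ wins with probability $e^{-L_s(y)}$ under $\beta$, and with probability $e^{-L_s(y')}$ under $\beta'$.

Fix $i$ and a value $v>b_1$ that has a unique best response in both equilibria. Let $s=(i,b)$ and $s'=(i,b')$ be its slots under $\beta$ and $\beta'$. Both are live, and
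\begin{align*}
\ln(v-b)-L_s(y)&\ge\ln(v-b')-L_{s'}(y),\\
\ln(v-b')-L_{s'}(y')&\ge\ln(v-b)-L_s(y').
\end{align*}
Adding these gives $L_{s'}(y-y')-L_s(y-y')\ge0$, with strict inequality if $b\ne b'$. Integrate this quantity with respect to $\omega_i$ and sum over $i$. The result is
\[
-\sum_{s\in S}(y_s-y'_s)\,L_s(y-y').
\]
This is $0$ by Lemma~\ref{lem:constantsum}, because $y(S_i)=y'(S_i)$ for all $i$. So $b=b'$ for $\omega_i$-almost all $v$, and hence for $F_i$-almost all $v$.
\end{proof}

\section{Subjective Priors}\label{sec:subjective}

Our algorithms use the common prior in one place: the weight of a type is the same for all of its opponents. Without this property the interaction is no longer constant-sum, and the problem is hard.

\begin{theorem}\label{thm:hard}
It is PPAD-hard to compute a $\frac1{2000}$-MBNE of a DFPA with subjective priors and priority tie-breaking, even if $B=\{0,\frac1{10},\frac2{10}\}$ and each bidder has at most two values.
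\end{theorem}

As in the proof for uniform tie-breaking in~\cite{FGHK24}, we reduce from \textsc{Pure-Circuit}~\cite{DFHM22} and use the beliefs to wire the gates. The gadgets are specific to priority tie-breaking. With suitable values, a bidder imitates a rival of lower priority and does the opposite of a rival of higher priority. The proof is in Appendix~\ref{app:hardness}.

\section{Conclusion and Future Work}

Under priority tie-breaking, the first-price auction with independent private values reduces to a constant-sum game. This gives exact rational equilibria in polynomial time for discrete priors, and exponentially accurate equilibria for continuous priors, with no restriction on the number of bidders or bids.

The graph structure in Lemma~\ref{lem:integral} suggests looking for a combinatorial, strongly polynomial algorithm. It would also be useful to know whether the linear program helps to choose priorities, reserve prices or scoring rules that maximize equilibrium revenue. Finally, our argument needs winning probabilities to be products over the opponents. This fails when the priority order is hidden, and also when several units are sold. We leave open whether priority tie-breaking helps in the latter case.

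\appendix

\section{Strongly Monotone Variational Inequalities}\label{app:VI}

We apply the ellipsoid method to a Euclidean contraction, as in~\cite{HKS99}.

\begin{proof}[Proof of Lemma~\ref{lem:VI}]
Let $\Pi$ be the Euclidean projection onto $P$. It is nonexpansive, and it is computable in polynomial time by convex quadratic programming~\cite{KTK80}. Define
\[
\Psi(y)=\Pi\Bigl(\Pi(y)-\frac{\mu}{M^2}\Phi(\Pi(y))\Bigr),\qquad y\in\R^d.
\]
Expanding the square gives $\norm{\Psi(y)-\Psi(y')}^2\le(1-\mu^2/M^2)\norm{y-y'}^2$. So $\Psi$ is a contraction with factor $1-\kappa$, where $\kappa=\mu^2/(2M^2)$. Its fixed points are exactly the solutions of~\eqref{eq:VI}. Hence there is a unique solution $x^*$.

For $y\in\R^d$, write $g=y-\Psi(y)$ and $\rho=\norm{y-x^*}$. Then $\ip g{y-x^*}\ge\kappa\rho^2$ and $\kappa\rho\le\norm g\le2\rho$. Given a rational $y$, we compute a rational $\tilde g$ with $\norm{\tilde g-g}\le\kappa^2\gamma/16$.

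If $\norm{\tilde g}\le\kappa\gamma/2$, then $\rho\le\gamma$, and we stop and output $\Pi(y)$. Otherwise $\rho\ge\kappa\gamma/8$, so $\norm{\tilde g-g}\le\kappa\rho/2$. It follows that $\ip{\tilde g}{y-x^*}\ge\kappa\rho^2/2$ and $\norm{\tilde g}\le3\rho$. Let $Q$ be the ball around $x^*$ of radius $r=\kappa^2\gamma/48$. Since $r\le\kappa\rho/6$, we get $\ip{\tilde g}{x-y}\le0$ for all $x\in Q$. So $\tilde g$ defines a halfspace through $y$ that contains $Q$.

Run the central-cut ellipsoid method~\cite[Theorem~3.2.1]{GLS88}, starting from a ball that contains all points within distance $1$ of $P$. If each of its queries is answered by such a halfspace, then in polynomial time it produces an ellipsoid that contains $Q$ and has volume at most $(r/d)^d$. This is less than the volume of $Q$. So we must have stopped at one of the queries.
\end{proof}

\section{PPAD-Hardness for Subjective Priors}\label{app:hardness}

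\subsection{The \textsc{Pure-Circuit} Problem}

An instance consists of nodes and gates, and each node is the output of exactly one gate. The task is to label the nodes with $0$, $1$ or $\bot$ so that the following conditions hold.
\begin{itemize}
\item[---] A \textsf{NOT} gate with input $c\in\{0,1\}$ has output $1-c$.
\item[---] An \textsf{AND} gate has output $1$ if both inputs are $1$, and output $0$ if some input is $0$.
\item[---] A \textsf{PURIFY} gate has one input and two outputs. At least one output is in $\{0,1\}$. If the input is in $\{0,1\}$, then both outputs equal it.
\end{itemize}
The nodes of any one gate are distinct. This problem is PPAD-complete~\cite{DFHM22}.

\subsection{Construction of the Auction}

Let $b_1=1/10$ and $b_2=2/10$. Bidder $1$ always has value $0$. The other bidders form a \emph{top}, a \emph{middle} and a \emph{bottom} tier, in decreasing order of priority. Each such bidder $i$ has a parameter $\phi_i\in(0,5/6]$ and the value space $\{0,v_i\}$, where
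\[
v_i=\frac1{10}+\frac1{10(1-\phi_i)}\le1,\qquad\text{so that}\qquad v_i-b_2=\phi_i(v_i-b_1)\quad\text{and}\quad v_i-b_1\ge\frac1{10}.
\]
She also has one or two \emph{input} bidders. She believes that each input $j$ has value $v_j$ with probability $1/2$, and that all other bidders surely have value $0$. There are three kinds of bidders.
\begin{itemize}
\item[---] A \emph{$\theta$-threshold}, for $\theta\in\{1/3,2/3\}$, has one input of lower priority, and $\phi_i=1-\theta/2$.
\item[---] A \emph{conjunction} has two inputs of lower priority, and $\phi_i=3/8$.
\item[---] An \emph{inverter} has one input of higher priority, and $\phi_i=2/3$.
\end{itemize}
Each node is represented by a bottom inverter, whose input is determined by the gate that outputs the node.
\begin{itemize}
\item[---] For a \textsf{NOT} gate, a new top $\frac13$-threshold reads the input node, and the output node reads this threshold.
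\item[---] For an \textsf{AND} gate, a new top conjunction reads the two input nodes. A new middle inverter reads the conjunction, and the output node reads this inverter.
\item[---] For a \textsf{PURIFY} gate, a new top $\frac13$-threshold and a new top $\frac23$-threshold read the input node. Each is read by its own new middle inverter, and the two output nodes read one of these inverters each.
\end{itemize}

\subsection{Analysis}

\begin{proof}[Proof of Theorem~\ref{thm:hard}]
Fix an $\eps$-MBNE with $\eps=1/2000$. For $i\ne1$, let $x_i$ and $y_i$ be the probabilities that $i$ bids $b_2$ and $0$, respectively, at value $v_i$. Label $i$ with $1$ if $x_i\ge0.9$, with $0$ if $x_i\le0.1$, and with $\bot$ otherwise.

For $i\ne1$, the bid $0$ never wins. The bid $b_1$ wins whenever her inputs have value $0$, so its utility is at least $1/40$. Hence $y_i\le40\eps=1/50$. Let $\Gamma_i=\phi_iH_i(b_2)-H_i(b_1)$, so that
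\[
u_i(b_2;v_i)-u_i(b_1;v_i)=(v_i-b_1)\Gamma_i.
\]
If $\Gamma_i\ge1/20$, then $b_2$ is better than both other bids by at least $1/200$. So $1-x_i\le200\eps=0.1$, and $i$ has label $1$. Similarly, if $\Gamma_i\le-1/20$, then $i$ has label $0$. We now compute $\Gamma_i$ from~\eqref{eq:H}, under the beliefs of $i$.

\paragraph{Thresholds}
With input $j$ we have $H_i(b_2)=1$ and $H_i(b_1)=1-x_j/2$, so $\Gamma_i=(x_j-\theta)/2$. A $\frac13$-threshold thus has label $0$ if $x_j\le0.1$, and label $1$ if $x_j\ge1/2$. A $\frac23$-threshold has label $0$ if $x_j\le1/2$, and label $1$ if $x_j\ge0.9$. So both copy a label in $\{0,1\}$. For any $x_j$, at least one of the two has a label in $\{0,1\}$.

\paragraph{Conjunctions}
With inputs $j$ and $j'$ we have $\Gamma_i=3/8-(1-x_j/2)(1-x_{j'}/2)$. If both inputs have label $1$, then $\Gamma_i\ge0.375-0.55^2>1/20$. If some input has label $0$, then $\Gamma_i\le0.375-0.95\cdot0.5<-1/20$.

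\paragraph{Inverters}
With input $j$ we have $H_i(b_2)=1-x_j/2$ and $H_i(b_1)=(1+y_j)/2$, so $\Gamma_i=(1-2x_j)/6-y_j/2$. This exceeds $1/20$ if $j$ has label $0$, and it is below $-1/20$ if $j$ has label $1$.

\medskip
One inverter negates a label in $\{0,1\}$, and two in a row preserve it. The labels of the bottom bidders therefore satisfy all gates.
\end{proof}

\begin{thebibliography}{BLOPW23}
\small

\bibitem[Ath01]{Ath01}
S.~Athey. Single crossing properties and the existence of pure strategy equilibria in games of incomplete information. \emph{Econometrica}, 69(4):861--889, 2001.

\bibitem[BF98]{BF98}
L.~M. Bregman and I.~N. Fokin. On separable non-cooperative zero-sum games. \emph{Optimization}, 44(1):69--84, 1998.

\bibitem[BLOPW23]{BLOPW23}
M.~Bichler, S.~B. Lunowa, M.~Oberlechner, F.~R. Pieroth, and B.~Wohlmuth. On the convergence of learning algorithms in Bayesian auction games. arXiv:2311.15398, 2023.

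\bibitem[Bou87]{Bou87}
A.~Bouchet. Unimodularity and circle graphs. \emph{Discrete Mathematics}, 66:203--208, 1987.

\bibitem[CCCPS26]{CCCPS26}
M.~Chen, X.~Chen, H.~Cui, W.~Pires, and J.~Stockwell. On the complexity of mixed equilibria in first-price auctions with correlated priors. arXiv:2610.07858, 2026.

\bibitem[CCDP16]{CCDP16}
Y.~Cai, O.~Candogan, C.~Daskalakis, and C.~Papadimitriou. Zero-sum polymatrix games: A generalization of minmax. \emph{Mathematics of Operations Research}, 41(2):648--655, 2016.

\bibitem[CP23]{CP23}
X.~Chen and B.~Peng. Complexity of equilibria in first-price auctions under general tie-breaking rules. In \emph{STOC}, 2023. arXiv:2303.16388.

\bibitem[DFHM22]{DFHM22}
A.~Deligkas, J.~Fearnley, A.~Hollender, and T.~Melissourgos. Pure-Circuit: Strong inapproximability for PPAD. In \emph{FOCS}, 2022.

\bibitem[EG59]{EG59}
E.~Eisenberg and D.~Gale. Consensus of subjective probabilities: The pari-mutuel method. \emph{Annals of Mathematical Statistics}, 30(1):165--168, 1959.

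\bibitem[FGHK24]{FGHK24}
A.~Filos-Ratsikas, Y.~Giannakopoulos, A.~Hollender, and C.~Kokkalis. On the computation of equilibria in discrete first-price auctions. In \emph{EC}, 2024. Journal version: \emph{SIAM Journal on Computing}, 55(5):851--902, 2026. arXiv:2402.12068.

\bibitem[FGHK25]{FGHK25}
A.~Filos-Ratsikas, Y.~Giannakopoulos, A.~Hollender, and C.~Kokkalis. Equilibrium computation in first-price auctions with correlated priors. In \emph{EC}, 2025. arXiv:2506.05322.

\bibitem[FGHK26]{FGHK26}
A.~Filos-Ratsikas, Y.~Giannakopoulos, A.~Hollender, and C.~Kokkalis. Settling the complexity of equilibrium computation in symmetric first-price auctions. arXiv:2603.24317, 2026.

\bibitem[FGHLP23]{FGHLP23}
A.~Filos-Ratsikas, Y.~Giannakopoulos, A.~Hollender, P.~Lazos, and D.~Po\c{c}as. On the complexity of equilibrium computation in first-price auctions. \emph{SIAM Journal on Computing}, 52(1):80--131, 2023.

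\bibitem[GLS88]{GLS88}
M.~Gr\"otschel, L.~Lov\'asz, and A.~Schrijver. \emph{Geometric Algorithms and Combinatorial Optimization}. Springer, 1988.

\bibitem[HKS99]{HKS99}
Z.~Huang, L.~Khachiyan, and K.~Sikorski. Approximating fixed points of weakly contracting mappings. \emph{Journal of Complexity}, 15(2):200--213, 1999.

\bibitem[JL22]{JL22}
Y.~Jin and P.~Lu. First price auction is $1-1/e^2$ efficient. In \emph{FOCS}, 2022. arXiv:2207.01761.

\bibitem[KTK80]{KTK80}
M.~K. Kozlov, S.~P. Tarasov, and L.~G. Khachiyan. The polynomial solvability of convex quadratic programming. \emph{USSR Computational Mathematics and Mathematical Physics}, 20(5):223--228, 1980.

\bibitem[Leb99]{Leb99}
B.~Lebrun. First price auctions in the asymmetric $N$ bidder case. \emph{International Economic Review}, 40(1):125--142, 1999.

\bibitem[Leb06]{Leb06}
B.~Lebrun. Uniqueness of the equilibrium in first-price auctions. \emph{Games and Economic Behavior}, 55(1):131--151, 2006.

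\bibitem[MMRS94]{MMRS94}
R.~C. Marshall, M.~J. Meurer, J.-F. Richard, and W.~Stromquist. Numerical analysis of asymmetric first price auctions. \emph{Games and Economic Behavior}, 7(2):193--220, 1994.

\bibitem[MR00]{MR00}
E.~Maskin and J.~Riley. Equilibrium in sealed high bid auctions. \emph{Review of Economic Studies}, 67(3):439--454, 2000.

\bibitem[MR03]{MR03}
E.~Maskin and J.~Riley. Uniqueness of equilibrium in sealed high-bid auctions. \emph{Games and Economic Behavior}, 45(2):395--409, 2003.

\bibitem[Nas51]{Nas51}
J.~Nash. Non-cooperative games. \emph{Annals of Mathematics}, 54(2):286--295, 1951.

\bibitem[Vic61]{Vic61}
W.~Vickrey. Counterspeculation, auctions, and competitive sealed tenders. \emph{Journal of Finance}, 16(1):8--37, 1961.

\bibitem[WSZ20]{WSZ20}
Z.~Wang, W.~Shen, and S.~Zuo. Bayesian Nash equilibrium in first-price auction with discrete value distributions. In \emph{AAMAS}, pages 1458--1466, 2020.

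\end{thebibliography}

\end{document}
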